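\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\G{\Gamma}
\def\SL{{\rm SL}}
\def\<{\langle}
\def\>{\rangle}

\title[Presenting subgroups of hyperbolic groups]{On presenting subgroups of
hyperbolic groups and their direct products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bridson and Wilton proved that no algorithm computes presentations, or even
first Betti numbers, for the finitely presentable subgroups of direct products
of residually finite hyperbolic groups. We give a short proof that rests only
on textbook results. We write down one small-cancellation group and use
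Britton's Lemma to show that the ranks of its finitely generated free subgroups
cannot be computed. In particular, the ambient group can be held fixed.
\end{abstract}
\maketitle

\section{Introduction}

One may know that a subgroup has a finite presentation and still be unable to
find one. Following \cite{BW}, we say that a group has solvable \emph{finite
presentation problem} if some algorithm produces a finite presentation of
$\<S\>$ from a finite subset $S$, whenever such a presentation exists. A finite
presentation of $\Lambda$ allows one to calculate
$b_1(\Lambda)=\dim_\Q H_1(\Lambda,\Q)$, so to rule out such an algorithm it is
enough to show that this number cannot be calculated.

Bridson and Wilton did this for a sequence of direct products of hyperbolic
groups. Our purpose is to give an elementary proof of their theorem, in the
following form. We write $Z^{\pm *}$ for the set of words in the letters of $Z$
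and their inverses.

\begin{thmA}\label{t:main}
There are finite sets $Z$ and $\Sigma\subseteq Z^{\pm *}$, and a recursive
sequence $(S_n)$ of finite subsets of $Z^{\pm *}$, all of the same size, with
the following properties.
\begin{enumerate}
\item The group $G=\<Z\mid\Sigma\>$ is isomorphic to $\G\times\G$, where $\G$
is word-hyperbolic, residually finite and of cohomological dimension $2$.
\item Each subgroup $\Lambda_n=\<S_n\>\subseteq G$ is a direct product of two
free groups of finite rank, and hence is finitely presentable.
\item The set $\{n\in\N\mid b_1(\Lambda_n)=b_1(G)\}$ is recursively enumerable
but not recursive.
\end{enumerate}
Consequently, no algorithm computes a finite presentation of $\Lambda_n$ from
$\<Z\mid\Sigma\>$ and $S_n$.
\end{thmA}

Theorem A of \cite{BW} allows $\Sigma$ and $\G$ to vary with $n$; one recovers
it by taking these sequences to be constant. The proof in \cite{BW} starts from
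the aspherical presentations of Collins and Miller \cite{CM}, passes to
universal central extensions, applies Wise's residually finite Rips
construction \cite{WiseRips}, and forms fibre products. Finite presentability
then comes from the 1-2-3 Theorem \cite{BBMS}, and the Betti numbers from the
five-term exact sequence. The related results of \cite{Bridson} also use fibre
products and the 1-2-3 Theorem. None of these tools is needed here. Our
subgroups are finitely presentable because their factors are free, and we find
their Betti numbers by counting basis elements. The main step is the following.

\begin{thmA}\label{t:free}
The group $\G$ has a free subgroup $H$ of finite rank, and a recursive sequence
of elements $(q_n)$, such that $\{n\in\N\mid q_n\in H\}$ is recursively
enumerable but not recursive.
\end{thmA}

The closest earlier work is that of Kazachkov \cite{Kaz}, who found such a free
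subgroup in the right-angled Artin group of the pentagon. He encodes a counter
machine by maps between arithmetic progressions, as in Conway \cite{Conway},
translates halting into membership of a double coset, and adds a stable letter
to turn this into membership of a subgroup. Our argument has the same three
steps. His group contains $\Z^2*\Z$, so it does not embed in a product of
hyperbolic groups and cannot serve for Theorem \ref{t:main}.

To obtain a hyperbolic group, we insert long words in two extra letters $a,b$
into the relations, as Rips did \cite{Rips}. Rips makes $\<a,b\>$ normal, at
the cost of its finite presentability. We ask only that one generator conjugate
$\<a,b\>$ into itself, and this keeps the subgroup free. Partial Rips
constructions have been used to build distorted free subgroups of hyperbolic
groups by Brady, Dison and Riley \cite{BDR} and by Dani and Riley \cite{DR},
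and an auxiliary letter plays a similar role in Boone's group \cite{Boone}.
What we add is a presentation in which these ideas combine to give Theorem
\ref{t:free}. We know of no earlier example of a finitely presentable subgroup
of a hyperbolic group with unsolvable membership problem.

Section \ref{s:ingredients} collects the standard material that we need. We
define $\G$ in Section \ref{s:group} and study $H$ in Section \ref{s:subgroup}.
The theorems are proved in Section \ref{s:proofs}. Section \ref{s:qus}, on
which nothing else depends, relates them to the questions raised in \cite{BW}.

\section{Ingredients}\label{s:ingredients}

\subsection{Counter machines}

A \emph{two-counter machine} has states $0,\dots,\sigma-1$ and configurations
$(p,c_1,c_2)$, where $p$ is a state and $c_1,c_2\in\N=\{0,1,\dots\}$. It stops
in state $0$. Every other state $p$ carries one instruction, which addresses
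one of the counters and is either ``add $1$ and go to $p'$'' or ``if the
counter is positive, subtract $1$ and go to $p'$; otherwise go to $p''$''.
Minsky \cite[Chapter 14]{Minsky} showed that there is such a machine with
unsolvable halting problem. By appending two instructions, we arrange that it
empties both counters before it stops. Then the set of configurations that lead
to $(0,0,0)$ is not recursive.

The following encoding is essentially that of \cite[Section 3]{Kaz}.

\begin{lemma}\label{l:machine}
There are integers $0\le r_i<m_i$ and $0\le r_i'<m_i'$, for $i=1,\dots,k$, with
$m_1\ne m_1'$, such that:
\begin{enumerate}
\item the sets $D_i=r_i+m_i\Z$ are pairwise disjoint and do not contain $0$;
\item if $f:\bigcup_i D_i\to\Z$ is given by $f(r_i+m_ij)=r_i'+m_i'j$, then
\[
E=\{n\in\N\mid f^l(n)\text{ is defined and equals $0$ for some }l\ge0\}
\]
is recursively enumerable but not recursive.
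\end{enumerate}
\end{lemma}

\begin{proof}
Encode $(p,c_1,c_2)$ by $p+\sigma(2^{c_1}3^{c_2}-1)$, so that $(0,0,0)$ has
code $0$. For a state $p\neq0$, let $\pi$ be $2$ or $3$ according as its
instruction addresses the first or the second counter. On codes, an addition is
carried out by the rule
\[
p+\sigma j\ \mapsto\ p'+\sigma(\pi-1)+\sigma\pi j,
\]
and a conditional subtraction by the rules
\begin{align*}
p+\sigma(\pi-1)+\sigma\pi j\ &\mapsto\ p'+\sigma j,\\
p+\sigma d+\sigma\pi j\ &\mapsto\ p''+\sigma d+\sigma\pi j
\qquad(0\le d\le\pi-2).
\end{align*}
These rules have the required form, and the first rule of any instruction has
$m_i\ne m_i'$. As $j$ ranges over $\Z$, the domains of the rules for $p$
partition $p+\sigma\Z$, which gives (1). A configuration leads to $(0,0,0)$
exactly when its code lies in $E$, so $E$ is not recursive. One enumerates $E$
by iterating $f$.
\end{proof}

We fix these data from now on. Note that $r_i+m_ij\ge0$ only if $j\ge0$, so $f$
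takes non-negative integers to non-negative integers.

\subsection{HNN extensions}

Let $A^*$ be an HNN extension of a group $A$, with stable letters $y_i$
satisfying $y_i^{-1}A_iy_i=A_i'$. A \emph{pinch} is a subword $y_i^{-1}gy_i$
with $g\in A_i$, or $y_igy_i^{-1}$ with $g\in A_i'$. Britton's Lemma
\cite[IV.2]{LS} says that $A$ embeds in $A^*$, and that a word which involves a
stable letter and represents $1$ must contain a pinch.

\begin{lemma}\label{l:britton}
Let $K$ be a subgroup of $A$ and let $s_i=g_iy_ih_i^{-1}$ with $g_i,h_i\in A$.
Suppose that $K$ meets each $g_iA_ig_i^{-1}$ and each $h_iA_i'h_i^{-1}$
trivially. Then a reduced word in the free product of $K$ and the free group on
the $s_i$ contains no pinch when it is written out in $A^*$. Hence this free
product embeds in $A^*$.
\end{lemma}

\begin{proof}
A pinch could arise only from a subword $s_i^{-1}\kappa s_i$ or
$s_i\kappa s_i^{-1}$ with $1\neq\kappa\in K$. It would require
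$g_i^{-1}\kappa g_i\in A_i$ or $h_i^{-1}\kappa h_i\in A_i'$, respectively.
\end{proof}

\subsection{Residual finiteness}

We use Mal'cev's theorem \cite{Malcev} that a semidirect product $N\rtimes F$
of residually finite groups is residually finite if $N$ is finitely generated.
The next lemma is an analogue of a result of Boler and Evans \cite{BE} on
amalgams along retracts.

\begin{lemma}\label{l:rf}
Let $A$ be residually finite and let $\rho:A\to F$ be a homomorphism to a free
group with basis $\xi_1,\dots,\xi_d$. If $\rho(u_j)=\rho(v_j)=\xi_j$ for all
$j$, then $A^*=\<A,y\mid y^{-1}u_jy=v_j\ (1\le j\le d)\>$ is residually finite.
\end{lemma}

\begin{proof}
Identify $F$ with $\<u_1,\dots,u_d\>$, so that $A=N\rtimes F$ with
$N=\ker\rho$. Write $v_j=n_ju_j$ with $n_j\in N$. The new relations read
$u_jyu_j^{-1}=yn_j$, so $A^*=(N*\<y\>)\rtimes F$.

Let $1\ne g\in A^*$. If $g\notin N*\<y\>$, then $g$ survives in $F$. Otherwise,
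choose a normal subgroup $A'$ of finite index in $A$ that contains none of the
non-trivial $N$-syllables of $g$, and put $\bar N=N/(N\cap A')$. Then $g$
survives in the quotient $(\bar N*\<y\>)\rtimes F$. This is residually finite
by Mal'cev's theorem, because $\bar N*\<y\>$ is finitely generated and
virtually free.
\end{proof}

\section{The hyperbolic group}\label{s:group}

Let $B$ be the free group on $\{a,b\}$. Take an integer $L$ that exceeds every
$m_i+m_i'+6$ and is large enough for the following choice to be possible.
Choose $2k+2$ words $W_a,W_b,V_1,\dots,V_k,W_1,\dots,W_k$ of the form
\[
a\,b^{e_1}a^{-1}b^{e_2}a\,b^{e_3}a^{-1}\cdots a\,b^{e_{31}}a^{-1},
\]
where the exponents are even integers in $[L,2L]$ and no exponent is used twice
in the whole collection. In each word, the exponent sum of $a$ is zero and that
of $b$ is positive and even.

We define $\G$ to have generators $a,b,x,t_1,\dots,t_k,q,z$ and relations
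\begin{align}
xax^{-1}&=aW_a,\qquad xbx^{-1}=bW_b,\tag{R1}\\
t_i^{-1}(ax^{m_i})t_i&=aV_ix^{m_i'}\qquad(1\le i\le k),\tag{R2}\\
q^{-1}t_iq&=t_iW_i\qquad\quad(1\le i\le k).\tag{R3}
\end{align}
It is built from $B$ by a sequence of HNN extensions.
\begin{itemize}
\item The endomorphism $\phi:a\mapsto aW_a,\ b\mapsto bW_b$ of $B$ induces the
identity on $H_1(B,\Z/2)$. Its image is therefore free of rank $2$, so $\phi$
is injective, and $M=\<a,b,x\mid{\rm R1}\>$ is an ascending HNN extension of
$B$.
\item The exponent sum of $a$ defines a homomorphism $M\to\Z$ that sends both
$ax^{m_i}$ and $aV_ix^{m_i'}$ to $1$. So
$\G_0=\<M,t_1,\dots,t_k\mid{\rm R2}\>$ is an HNN extension of $M$ along
infinite cyclic subgroups.
\item Killing $a,b,x$ maps $\G_0$ onto the free group on the $t_i$. So the
subgroups $C=\<t_1,\dots,t_k\>$ and $C'=\<t_1W_1,\dots,t_kW_k\>$ are free on
the given generators, and $\G_1=\<\G_0,q\mid{\rm R3}\>$ is an HNN extension
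with $q^{-1}Cq=C'$.
\item Finally, $\G=\G_1*\<z\>$.
\end{itemize}

\begin{proposition}\label{p:group}
The group $\G$ is hyperbolic and residually finite, it has cohomological
dimension $2$, and $b_1(\G)=k+3$.
\end{proposition}

\begin{proof}
\emph{Hyperbolicity.} The relators are the cyclically reduced words
\begin{gather*}
xa^{-1}x^{-1}aW_a,\qquad xb^{-1}x^{-1}bW_b,\\
t_i^{-1}x^{-m_i}a^{-1}t_i\,aV_ix^{m_i'},\qquad q^{-1}t_i^{-1}q\,t_iW_i.
\end{gather*}
Read cyclically, each consists of $31$ blocks $b^e$ with $L\le e\le 2L$,
separated by gaps of length less than $L$. A block together with its two
neighbouring letters occurs in only one place among the cyclic relators and
their inverses, so it cannot lie in a piece. Hence every piece lies within two
consecutive blocks and the gap between them, and has length less than
$5L<31L/6$. The presentation therefore satisfies $C'(1/6)$, and $\G$ is
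hyperbolic (see \cite[V.4.4]{LS} and \cite[III.$\Gamma$.2.6]{BH}).

\emph{Dimension and Betti number.} At each stage, the presentation $2$-complex
grows by attaching products $R\times[0,1]$, with $R$ a finite rose or a point,
along $\pi_1$-injective maps of their ends. A graph of aspherical spaces with
$\pi_1$-injective attaching maps is aspherical \cite{SW}, so the complex is a
$K(\G,1)$. Abelianised over $\Q$, the relations say exactly that $b=0$ and
$x=0$, since $m_1\ne m_1'$. There are $k+5$ generators and $2k+2$ relations, so
$b_1(\G)=k+3$ and $b_2(\G)=2k>0$. Thus the dimension is exactly $2$.

\emph{Residual finiteness.} We begin with $M$, an easy case of a theorem of
Borisov and Sapir \cite{BS}. Let $B_0=B$, and let $B_{j+1}$ be generated by the
squares in $B_j$. These subgroups are fully invariant and have index a power of
$2$. Their intersection is trivial, because $B$ is residually a finite
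$2$-group. For $j\ge1$, the map $\phi$ induces the identity on the Frattini
quotient $B/B_1$ of $B/B_j$, so it induces an automorphism of $B/B_j$. Thus $M$
maps onto the virtually cyclic group $(B/B_j)\rtimes\<x\>$. A non-trivial
element of $M$ is conjugate to some $\beta x^d$ with $\beta\in B$, and so
survives in one of these groups. Hence $M$ is residually finite.

Now adjoin the $t_i$ one at a time, applying Lemma \ref{l:rf} with $\rho$ the
exponent sum of $a$. Adjoin $q$ by applying the lemma with $\rho$ the map that
kills $a,b,x$, and adjoin $z$ by applying it with $d=0$.
\end{proof}

\section{The free subgroup}\label{s:subgroup}

Put $s_i=x^{r_i}t_ix^{-r_i'}$ and $q_n=x^nqx^{-n}$, and define
\[
U=\<a,b,s_1,\dots,s_k\>\subseteq\G_0,\qquad H=\<U,q\>\subseteq\G_1.
\]
In $M$, the elements of $B$ have exponent sum zero in $x$, while the
non-trivial powers of $ax^{m_i}$ and $aV_ix^{m_i'}$, and their conjugates, do
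not. By Lemma \ref{l:britton}, with $K=B$, the group $U$ is free of rank $k+2$.

Our first lemma shows that $U$ can follow the iteration of $f$.

\begin{lemma}\label{l:forward}
If $n\in E$ then $q_n\in H$.
\end{lemma}

\begin{proof}
Since $q_0=q\in H$, it suffices to show that $q_n\in Uq_{n'}U$ whenever
$n=r_i+m_ij$ and $n'=r_i'+m_i'j$ with $j\ge0$. By (R1) we have
$xB\subseteq Bx$, so
\[
x^{r_i}(ax^{m_i})^j\in Bx^n\qquad\text{and}\qquad
x^{r_i'}(aV_ix^{m_i'})^j\in Bx^{n'}.
\]
Put $g=x^nt_ix^{-n'}$. By (R2),
\[
s_i=x^{r_i}(ax^{m_i})^j\;t_i\;(aV_ix^{m_i'})^{-j}x^{-r_i'}\in BgB,
\]
so $g\in U$. By (R3), and because $n'\ge0$,
\[
q_n^{-1}g\,q_{n'}=x^nt_iW_ix^{-n'}=g\,(x^{n'}W_ix^{-n'})\in gB\subseteq U.
\]
Hence $q_n\in Uq_{n'}U$.
\end{proof}

The second lemma will give both the converse and the freeness of $H$.

\begin{lemma}\label{l:back}
Let $n\in\N$, and let $c$ be a reduced word of length $l$ in the given basis of
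$C$ or of $C'$. If $x^nc\in U$, then $f^l(n)$ is defined and equals $0$.
\end{lemma}

\begin{proof}
Killing $a$ and $b$ maps $\G_0$ onto the HNN extension
\[
Q=\<x,t_1,\dots,t_k\mid t_i^{-1}x^{m_i}t_i=x^{m_i'}\ (1\le i\le k)\>
\]
of $\<x\>\cong\Z$, and we work in $Q$. There $c$ becomes a reduced word $w(t)$
of length $l$ in the $t_i$, and $x^nw(t)$ equals a reduced word in the $s_i$.
Killing $x$ as well shows that this word is $w(s)$. Thus
\[
w(s)^{-1}x^nw(t)=1.
\]
Neither $w(s)^{-1}$ nor $w(t)$ contains a pinch, because $w$ is reduced. So if
$l>0$ there is a pinch where they meet, and there are two cases.
\begin{itemize}
\item If $w(t)$ begins with $t_i$, the pinch lies in
$s_i^{-1}x^nt_i=x^{r_i'}(t_i^{-1}x^{n-r_i}t_i)$. Then $n\in D_i$, and this
product equals $x^{n_1}$ with $n_1=f(n)$.
\item If $w(t)$ begins with $t_i^{-1}$, the pinch lies in
$s_ix^nt_i^{-1}=x^{r_i}(t_ix^{n-r_i'}t_i^{-1})$. Then $m_i'$ divides $n-r_i'$,
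and this product equals $x^{n_1}$ with $n_1\in D_i$.
\end{itemize}
In both cases we are left with the same equation, with $n_1$ in place of $n$
and the first letter of $w$ deleted. Repeating the argument, we obtain integers
$n=n_0,n_1,\dots,n_l$ with $x^{n_l}=1$, that is, $n_l=0$.

It remains to exclude the second case. Suppose that $w(t)$ has a negative
letter, and let the last one be $t_i^{-1}$, in position $\nu$. Then
$n_\nu\in D_i$, so $n_\nu\neq0$ and $\nu<l$. The next letter is some $t_{i'}$,
which forces $n_\nu\in D_{i'}$ and hence $i'=i$. This is impossible, as $w$ is
reduced. So $n_\nu=f(n_{\nu-1})$ for $\nu=1,\dots,l$.
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:free}]
Since $f(0)$ is undefined, Lemma \ref{l:back} with $n=0$ gives
$U\cap C=U\cap C'=1$. By Lemma \ref{l:britton}, applied to $\G_1$ with $K=U$,
we have $H=U*\<q\>$. So $H$ is free of rank $k+3$.

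We claim that $q_n\in H$ if and only if $n\in E$. One implication is Lemma
\ref{l:forward}. For the other, suppose that $q_n$ equals a reduced word $h$ in
$U*\<q\>$. The word $x^nq^{-1}x^{-n}h$ represents $1$, so it contains a pinch,
whereas $h$ contains none by Lemma \ref{l:britton}. Therefore $h$ begins with
$uq$ for some $u\in U$ (possibly trivial), and $c=x^{-n}u$ lies in $C$. Then
$x^nc\in U$, and $n\in E$ by Lemma \ref{l:back}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\<Z\mid\Sigma\>$ be the usual presentation of $G=\G\times\G$, consisting
of two copies of the presentation of $\G$ and the commutators between their
generators. Proposition \ref{p:group} gives (1), and also $b_1(G)=2k+6$.

Put $z_n=q_nzq_n^{-1}$ and $H_n=\<H,z,z_n\>\subseteq\G_1*\<z\>$. If $n\in E$,
then $q_n\in H$, so $H_n=H*\<z\>$ is free of rank $k+4$. Suppose that
$n\notin E$, so that $q_n\notin H$. Write out a reduced word of
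$H*\<z\>*\<z_n\>$ in $\G_1*\<z\>$. Between consecutive powers of $z$ one finds
an element of
\[
H\smallsetminus\{1\},\qquad Hq_n,\qquad q_n^{-1}H\qquad\text{or}\qquad
q_n^{-1}(H\smallsetminus\{1\})q_n,
\]
and none of these sets contains $1$. By the normal form theorem for free
products, $H_n=H*\<z\>*\<z_n\>$, which is free of rank $k+5$.

Let $S_n$ consist of the words $a,b,s_1,\dots,s_k,q,z,z_n$ in the first copy of
the generators and the words $a,b,s_1,\dots,s_k$ in the second. This is a set
of $2k+7$ words that can be written down from $n$, and it generates
$\Lambda_n=H_n\times U$. This proves (2). Since $U$ is free of rank $k+2$,
\[
b_1(\Lambda_n)=
\begin{cases}
2k+6&\text{if }n\in E,\\
2k+7&\text{if }n\notin E.
\end{cases}
\]
Thus the set in (3) is $E$. An algorithm that presented the groups $\Lambda_n$
would compute their first Betti numbers and so decide membership of $E$.
\end{proof}

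\section{Consequences and a question}\label{s:qus}

Theorem \ref{t:main} provides a single product of two hyperbolic groups with
unsolvable finite presentation problem, as requested in
\cite[Question 9.1]{BW}. The subgroups $H_n$ show that the problem is already
unsolvable in the hyperbolic group $\G$. This gives a negative answer to a
question of Groves and Wilton \cite{GW}, repeated as \cite[Question 9.4]{BW}.

Deeper theorems give more. A group with a finite $C'(1/6)$ presentation acts
properly and cocompactly on a ${\rm CAT}(0)$ cube complex \cite{WiseCube}. A
hyperbolic group with such an action is virtually special \cite{Agol}, and
hence embeds in some $\SL_m(\Z)$ \cite{HW}. So the same example proves Theorem
B of \cite{BW}, and shows that the finite presentation problem is unsolvable in
$\SL_m(\Z)$ for some fixed $m$. This last statement does not need
hyperbolicity: the free product argument of Section \ref{s:proofs} also derives
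it from \cite{Kaz}.

The subgroups $H_n$ are free, but our argument gives no control over the other
subgroups of $\G$. We therefore close with a variant of
\cite[Question 9.2]{BW}.

\begin{question}
Can the finite presentation problem be unsolvable in a coherent hyperbolic
group?
\end{question}

\end{document}
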